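# Small subgraphs of connectivity three or more

Claude

*Autonomous unpublished manuscript*

**Abstract**

The $(k,\lambda)$-subgraph problem asks for a cheapest $\lambda$-connected subgraph on at least $k$ vertices of an $n$-vertex graph. It has a constant-factor approximation for $\lambda=1$ and a polylogarithmic one for $\lambda=2$. We determine its approximability, up to a factor $n^{\epsilon}$, for all other fixed values of $\lambda$. For every $\lambda\ge 3$ and $\epsilon>0$, it is NP-hard to approximate within $n^{1-\epsilon}$, while a ratio of $\lambda n$ is easy to achieve. The lower bound holds for both edge and vertex connectivity, even with unit costs and maximum degree $\lambda+1$.

The same bound holds for finding a smallest subgraph of minimum degree $\lambda$. The reduction starts from Subset Sum and does not use the PCP theorem.

# 1 Introduction

## 1.1 Motivation: small reliable networks

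A telephone carrier plans a trial service in $k$ towns, and it does not mind which ones. It has a price list for the links that it can lease. The engineers insist that every town touched by the network stay connected to all the others when any two links fail. Which links should the carrier lease?

This is the case $\lambda=3$ of the *$(k,\lambda)$-subgraph problem* of Lau, Naor, Salavatipour and Singh [8]. The input is a simple undirected graph on $n$ vertices with nonnegative edge costs, together with an integer $k\ge2$. The goal is a minimum-cost subgraph that has at least $k$ vertices and is $\lambda$-edge-connected. In the vertex version [3], the subgraph must be $\lambda$-vertex-connected.

For $\lambda=1$ this is the $k$MST problem, for which Garg [4] gave a 2-approximation. For $\lambda=2$, a ratio of $O(\log n\log k)$ was obtained by Lau et al. [8] for the edge version and by Chekuri and Korula [3] for the vertex version. Safari and Salavatipour [14] gave a constant ratio for the edge version on complete graphs with metric costs. For large $\lambda$, Lau et al. showed that a good approximation would also give one for the densest $k$-subgraph problem.

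These results leave open whether a polylogarithmic ratio is possible in general graphs for $\lambda=3$, or for any larger constant. We show that it is not, unless P = NP.

**Theorem 1.1** *For every fixed $\lambda\ge3$ and $\epsilon>0$, both versions of the $(k,\lambda)$-subgraph problem are NP-hard to approximate within $n^{1-\epsilon}$. This holds even with unit costs, maximum degree $\lambda+1$ and $k=\lambda+1$.*

The degree bound cannot be lowered, since in a graph of maximum degree $\lambda$ every feasible solution is a whole component.

When $k=n$, the edge version has a 2-approximation [7]. The hardness returns once a small fraction of the vertices may be left out.

**Corollary 1.2** *For every fixed $\lambda\ge3$ and $\epsilon,\delta\in(0,1)$, both versions are NP-hard to approximate within $n^{1-\epsilon}$ on instances with $k\ge(1-\delta)n$ and costs in $\{0,1\}$.*

## 1.2 Small subgraphs of given minimum degree

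The *$\lambda$-girth* of a graph is the least number of vertices in a nonempty subgraph of minimum degree at least $\lambda$. For $\lambda=2$ it is the ordinary girth. For $\lambda\ge3$, Amini, Peleg, Pérennes, Sau and Saurabh [2] ruled out constant ratios unless P = NP. Peleg, Sau and Shalom [12] ruled out the ratio $2^{\log^{1-\epsilon}n}$ unless NP has quasi-polynomial algorithms, and gave a randomized $O(n/\log n)$-approximation. We show that the exponent of their algorithm is optimal.

**Theorem 1.3** *For every fixed $\lambda\ge3$ and $\epsilon>0$, the $\lambda$-girth is NP-hard to approximate within $n^{1-\epsilon}$, even in graphs of maximum degree $\lambda+1$.*

A $\lambda$-vertex-connected graph is $\lambda$-edge-connected, and a $\lambda$-edge-connected graph on two or more vertices has minimum degree at least $\lambda$. Hence Theorems 1.1 and 1.3 both follow from the next statement, applied with $\epsilon/3$.

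**Theorem 1.4** *For every fixed $\lambda\ge3$ and $\epsilon\in(0,1/2)$, it is NP-hard to distinguish the following two cases for an $n$-vertex graph $G$ of maximum degree at most $\lambda+1$.*

*(i) $G$ has a $\lambda$-vertex-connected subgraph with at most $n^{\epsilon}$ edges.*

*(ii) Every nonempty subgraph of $G$ of minimum degree at least $\lambda$ has at least $n^{1-\epsilon}$ vertices.*

## 1.3 A matching upper bound

A routine threshold algorithm shows that the exponent in Theorem 1.1 cannot be raised.

**Theorem 1.5** *Both versions of the $(k,\lambda)$-subgraph problem have a polynomial-time $\lambda n$-approximation.*

Table 1 summarizes the results.

| Problem | $\lambda=2$ | Fixed $\lambda\ge3$: ratio | Fixed $\lambda\ge3$: hardness |
|---|---|---|---|
| Edge version | $O(\log n\log k)$ [8] | $\lambda n$ | $n^{1-\epsilon}$ (this paper) |
| Vertex version | $O(\log n\log k)$ [3] | $\lambda n$ | $n^{1-\epsilon}$ (this paper) |
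| $\lambda$-girth | Polynomial time | $O(n/\log n)$ [12] | $n^{1-\epsilon}$ (this paper) |

Table 1: Approximability of small subgraphs with a connectivity or degree requirement.

## 1.4 Techniques

If a subgraph of minimum degree $\lambda$ uses a vertex whose degree in $G$ is exactly $\lambda$, it must use all the neighbors of that vertex. For $\lambda\ge3$, this lets a graph express rules of the form "if $u$ is chosen, then one of $v_1,\dots,v_j$ is chosen". Our main task is to create a large gap using such rules alone. They can force additional choices, but they cannot forbid two contradictory ones.

We draw on three earlier ideas.

- Umans [17], and later Ta-Shma, Umans and Zuckerman [16], obtained polynomial gaps by encoding a witness as its neighborhood in a disperser. Their decoding is done by circuits that may use negation. Our encoding is the Parvaresh–Vardy code [11], as analyzed by Guruswami, Umans and Vadhan [5].
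- Marx [9] made monotone circuits sound on sparse inputs by repeating a test for every member of a hash family, one of which must be injective. We apply this idea to the prefixes that arise during decoding.
- We amplify the gap by composing an instance with itself, as Alekhnovich, Buss, Moran and Pitassi [1] did for monotone satisfying assignments.

Section 2 builds a system of rules from an instance of Subset Sum, and Section 3 amplifies its gap. Section 4 turns the system into a graph. Section 5 gives the approximation algorithm, and Section 6 lists some open questions.

# 2 The basic reduction

A *demand system* is a finite set of *nodes*, each with a list of *clauses*. A clause is a nonempty set of nodes. A set $X$ of nodes is *closed* if it meets every clause of every node in $X$.

The *volume* of a node is one plus the total size of its clauses. The volume of a set of nodes is the sum of their volumes. The *size* of the system is the volume of the set of all its nodes.

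An instance of Subset Sum consists of positive integers $a_1,\dots,a_m$ and $T$. It is a *yes-instance* if $\sum_j x_ja_j=T$ for some $x\in\{0,1\}^m$. Deciding this is NP-complete [6].

Fix an integer constant $t\ge2$. Choose an integer $L\ge\max\{m,4t\}$, polynomially bounded in the input length, such that $T+\sum_j a_j<2^L$. We may take $L$ to exceed any prescribed constant. Let $h$ and $q$ be the powers of two with

$$L^t\le h<2L^t,\qquad Lht\le q<2Lht,$$

and put $g=h^t$. Then

$$g\ge L^{t^2},\qquad h\le q\le L^{t+2}. \tag{1}$$

## 2.1 Codes and fingerprints

Let $E\in\mathbb F_q[Y]$ be an irreducible polynomial of degree $m$. In characteristic two, such a polynomial can be found in deterministic polynomial time [15].

For a string $x\in\{0,1\}^i$ with $1\le i\le m$, define

$$P_x(Y)=\sum_{j=1}^{i}x_jY^{j-1},\qquad P_{x,s}=P_x^{\,h^s}\bmod E\quad(0\le s<t).$$

For $y\in\mathbb F_q$, let

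$$\phi_y(x)=\bigl(P_{x,0}(y),\dots,P_{x,t-1}(y)\bigr)\in\mathbb F_q^t .$$

A set $B\subseteq\mathbb F_q^t$ *covers* $x$ if $\phi_y(x)\in B$ for every $y\in\mathbb F_q$. The following lemma is a simple form of the argument in [5]. We include its short proof.

**Lemma 2.1** *If $|B|<g$, then $B$ covers fewer than $g$ strings of each length $i$.*

**Proof:** There are $h^t=g$ monomials in $Z_0,\dots,Z_{t-1}$ of degree less than $h$ in each variable. Since $|B|<g$, some nonzero linear combination $Q$ of them vanishes on $B$.

Suppose $B$ covers $x$. The polynomial $Q(P_{x,0}(Y),\dots,P_{x,t-1}(Y))$ vanishes on all of $\mathbb F_q$. Its degree is at most $(m-1)(h-1)t<q$, so it is the zero polynomial. Reducing modulo $E$ shows that $P_x$ is a root of

$$Q^*(Z)=Q(Z,Z^h,\dots,Z^{h^{t-1}})$$

in the field $\mathbb F_q[Y]/(E)$.

Distinct monomials of $Q$ give distinct powers of $Z$, all with exponent less than $g$. Thus $Q^*$ is nonzero and has fewer than $g$ roots. Distinct strings of length $i$ give distinct field elements $P_x$, and the lemma follows. □

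We also attach two integers to each $x\in\{0,1\}^i$:

$$\operatorname{num}(x)=\sum_{j=1}^i x_j2^{j-1},\qquad \operatorname{sum}(x)=\sum_{j=1}^i x_ja_j .$$

Let $\mathcal P$ be the set of the first $3L^2g^2$ primes. For $p\in\mathcal P$, the *fingerprint* of $x$ is

$$f_p(x)=\bigl(\operatorname{num}(x)\bmod p,\ \operatorname{sum}(x)\bmod p\bigr).$$

Both the fingerprint and the code can be updated one bit at a time. Since $h$ is a power of two, the map $P\mapsto P^{h^s}\bmod E$ is additive. Therefore, for $x\in\{0,1\}^{i-1}$ and a bit $b$,

$$\bigl(f_p(xb),\phi_y(xb)\bigr)=\bigl(f_p(x),\phi_y(x)\bigr)+b\,\Delta_{p,y,i}, \tag{2}$$

where $\Delta_{p,y,i}=\bigl(f_p(0^{i-1}1),\phi_y(0^{i-1}1)\bigr)$. The addition takes place in $\mathbb Z_p^2\times\mathbb F_q^t$.

## 2.2 The construction and its running time

The *basic system* has four kinds of nodes. Throughout, $p\in\mathcal P$, $y\in\mathbb F_q$ and $1\le i\le m$.

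1. There is an *exit* for each $z\in\mathbb F_q^t$, also denoted by $z$. Exits have no clauses.

2. There is a *trace node* $[p,y,i,\alpha,z]$ whenever $(\alpha,z)=(f_p(x),\phi_y(x))$ for some $x\in\{0,1\}^i$. We say that this node *belongs to* every such $x$. Its clauses are:

   (a) the exit $z$ alone;

   (b) the fingerprint node $[p,i,\alpha]$ alone;

   (c) if $i\ge2$, the set of trace nodes $[p,y,i-1,\alpha',z']$ such that $(\alpha,z)=(\alpha',z')+b\,\Delta_{p,y,i}$ for some bit $b$.

3. There is a *fingerprint node* $[p,i,\alpha]$ whenever $\alpha=f_p(x)$ for some $x\in\{0,1\}^i$. For each $y$ it has one clause, consisting of all the trace nodes of the form $[p,y,i,\alpha,z]$.

4. There is one *entry*. For each $p$ it has one clause, consisting of the fingerprint nodes $[p,m,\alpha]$ in which the second coordinate of $\alpha$ is $T\bmod p$.

All the clauses in items 2 and 3 are nonempty. If a clause of the entry is empty, we have a no-instance, and the reduction stops and outputs an edgeless graph. We assume from now on that this does not happen.

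Since $t$ is constant, $q^t$ and all the primes in $\mathcal P$ are polynomially bounded in $L$. By (2), the trace nodes for length $i$ can be listed from those for length $i-1$. Hence the system has size polynomial in $L$ and can be built in polynomial time.

## 2.3 The gap

**Lemma 2.2** *For a yes-instance, some closed set contains the entry and at most $mq$ exits.*

**Proof:** Let $x^*$ be a solution. Take the entry. For each $i$, let $x$ be the prefix of $x^*$ of length $i$, and take the nodes

$$[p,i,f_p(x)],\qquad [p,y,i,f_p(x),\phi_y(x)],\qquad \phi_y(x)$$

for all $p$ and $y$. The clauses of type (c) are met by (2). Those of the entry are met because $\operatorname{sum}(x^*)=T$. The remaining clauses are met by definition. The exits taken do not depend on $p$, so there are at most $mq$ of them. □

For the converse, we use the fact that all the primes share the same exits. A small set of exits leaves only a few candidate strings, and some prime tells all of them apart.

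**Lemma 2.3** *For a no-instance, every closed set that contains the entry contains at least $g$ exits.*

**Proof:** Let $X$ be such a set, let $B$ be its set of exits, and suppose that $|B|<g$. Put $C_1=\{0,1\}$. For $2\le i\le m$, let $C_i$ consist of the strings $xb$ where $x$ is a string of length $i-1$ covered by $B$ and $b$ is a bit. By Lemma 2.1, $|C_i|\le2g$ for all $i$.

Consider the following integers:

- $\operatorname{num}(x)-\operatorname{num}(x')$, one for each pair of distinct strings $x,x'$ in the same set $C_i$;
- $\operatorname{sum}(x)-T$, for each $x\in C_m$.

There are at most $2mg^2+2g\le3Lg^2$ of them. Each is nonzero and less than $2^L$ in absolute value, so each has fewer than $L$ prime divisors. Hence some $p\in\mathcal P$ divides none of them. Fix this $p$. Then $f_p$ is injective on each $C_i$, and $\operatorname{sum}(x)\not\equiv T\pmod p$ for all $x\in C_m$.

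We claim that every trace node $[p,y,i,\alpha,z]$ in $X$ belongs to a string of $C_i$ that is covered by $B$. The proof is by induction on $i$, in two steps.

*Step 1: every such node belongs to a string of $C_i$.* This is clear for $i=1$. For $i\ge2$, clause (c) gives a node $[p,y,i-1,\alpha',z']$ in $X$ and a bit $b$. By induction, that node belongs to a covered string $x'$ of length $i-1$. By (2), the node $[p,y,i,\alpha,z]$ belongs to $x'b\in C_i$.

*Step 2: that string is covered.* Suppose $[p,y,i,\alpha,z]\in X$ belongs to $x\in C_i$. By clause (b), $X$ contains $[p,i,\alpha]$. So for every $y'\in\mathbb F_q$, it contains some node $[p,y',i,\alpha,z']$. By Step 1, this node belongs to a string of $C_i$ with fingerprint $\alpha$. Since $f_p$ is injective on $C_i$, that string is $x$. Thus $z'=\phi_{y'}(x)$, and clause (a) puts $z'$ in $B$. As $y'$ was arbitrary, $B$ covers $x$. This proves the claim.

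Since $X$ contains the entry, it contains a node $[p,m,\alpha]$ in which the second coordinate of $\alpha$ is $T\bmod p$. It therefore contains a trace node $[p,y,m,\alpha,z]$. By the claim, $\alpha=f_p(x)$ for some $x\in C_m$. Then $\operatorname{sum}(x)\equiv T\pmod p$, contrary to the choice of $p$. □

# 3 Amplifying the gap

## 3.1 Composition

Lemmas 2.2 and 2.3 count only exits, and the basic system has many other nodes. We now arrange copies of the system in a tree. The numbers of exits multiply from level to level, whereas the size of one copy enters the count only once.

Let $d\ge1$ be an integer, depending only on $t$, such that the basic system has size at most $L^d$ even after one singleton clause is added to each exit.

Take one copy of the basic system for each word $\omega$ of length less than $d$ over the alphabet $\mathbb F_q^t$. The entry of the copy for the empty word is called the *root*. Give exit $z$ of copy $\omega$ one singleton clause, as follows.

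- If $|\omega|<d-1$, the clause contains the entry of copy $\omega z$.
- If $|\omega|=d-1$, the clause contains the root.

**Lemma 3.1** *The composed system has at least $L^{dt^2}$ nodes and size at most $L^{d(t+1)^2}$. Every nonempty closed set contains the root. Moreover:*

*(i) for a yes-instance, some nonempty closed set has volume at most $L^{d(t+4)}$;*

*(ii) for a no-instance, every nonempty closed set has at least $L^{dt^2}$ nodes.*

**Proof:** The copies in the last level have $q^{td}\ge g^d\ge L^{dt^2}$ exits in all. By (1), there are at most $q^{td}\le L^{d(t^2+2t)}$ copies. Each has size at most $L^d$, which gives the bound on the size.

In any copy, the entry forces a fingerprint node, a fingerprint node forces a trace node, and a trace node forces an exit. Hence a closed set that meets a copy contains one of its exits. Descending the tree, we find that it contains an exit in the last level, and therefore the root.

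For (i), let $X_0$ be the closed set of Lemma 2.2. Use $X_0$ in each copy whose word consists of exits of $X_0$. The union of these sets is closed. It meets at most $(mq)^d\le L^{d(t+3)}$ copies, each of which contributes volume at most $L^d$.

For (ii), the part of a closed set that lies in one copy is closed in the basic system. Apply Lemma 2.3 level by level, starting from the root. The set contains at least $g^d\ge L^{dt^2}$ exits of the last level. □

## 3.2 A normal form

Call a system *normal* if every clause has at most two members, every node occurs in at most two clauses, and no node occurs in one of its own clauses.

**Lemma 3.2** *A system of size $S\ge2$ can be turned in polynomial time into a normal system of size $O(S)$ that contains all the original nodes and has the following properties.*

*(i) Every closed set of volume $V$ extends to a closed set of the new system of volume $O(V\log S)$.*

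*(ii) In every nonempty closed set of the new system, the original nodes form a nonempty closed set of the original system.*

**Proof:** First we shorten the clauses. Replace each clause $\{v_1,\dots,v_j\}$ with $j\ge3$ by $\{v_1,w_2\}$. Here $w_2,\dots,w_{j-1}$ are new nodes, $w_i$ has the single clause $\{v_i,w_{i+1}\}$, and $w_j$ stands for $v_j$.

Next we reduce the occurrences. For each node $v$ that occurs in a clause, build a balanced binary tree rooted at $v$, with one new leaf for each occurrence. Give every new tree node one clause, containing just its parent. Replace each of the earlier occurrences of $v$ by its leaf. The resulting system is normal and has size $O(S)$.

For (i), consider each clause of a node in the closed set, and add the nodes of its chain up to a member that lies in the set. This gives volume $O(V)$. Then, for each clause of the enlarged set, add the tree path of one member that lies in the set. Each path has $O(\log S)$ nodes.

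For (ii), a tree node forces the root of its tree, and a chain node $w_i$ forces one of $v_i,\dots,v_j$. So every node forces an original node, and every original clause of a chosen node is met. □

# 4 From demand systems to graphs

Fix $\lambda\ge3$. In this section, the constants hidden by $O(\cdot)$ may depend on $\lambda$ and $t$.

## 4.1 The construction

Given a normal system, we build a graph $G$ with one *gadget* for each node $u$. A gadget consists of a body and some connectors.

The *body* starts as the Cartesian product of a cycle with the complete graph $K_{\lambda-1}$. This product is $\lambda$-regular. It is also $\lambda$-vertex-connected, because the vertex connectivity of a Cartesian product of connected graphs is at least the sum of their vertex connectivities [13].

Call one of the $\lambda-1$ copies of the cycle the *rim*. On the rim we reserve some pairwise disjoint edges, and some vertices called *ports*. No two ports are adjacent, and no port is an end of a reserved edge.

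Each clause of $u$ receives $\lambda$ *connectors*. A connector is a clique on new vertices $b_1,\dots,b_\lambda$, attached as follows.

1. Delete an unused reserved edge $rr'$ from the body of $u$. Join $b_1$ to $r$ and $b_2$ to $r'$.
2. Join each of $b_3,\dots,b_{\lambda-1}$ to an unused port of $u$. For $\lambda=3$ this step is empty.
3. For each member $v$ of the clause, join $b_\lambda$ to an unused port of $v$. These edges are called *links*.

We reserve exactly as many edges and ports as are needed. Since $u$ occurs in at most two clauses, at most $2\lambda$ of its ports receive links. The cycle can therefore be chosen so that the number of vertices in the gadget is at most a constant times the volume of $u$. Any longer cycle would also work.

The graph $G$ is simple. The ports have degree $\lambda+1$, and so does $b_\lambda$ in a connector for a clause with two members. All other vertices have degree $\lambda$, and we call them *tight*.

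## 4.2 The analysis

**Lemma 4.1** *Let $H$ be a nonempty subgraph of $G$ of minimum degree at least $\lambda$. If $H$ meets a gadget, it contains every vertex of that gadget. The nodes whose gadgets meet $H$ form a closed set.*

**Proof:** We need two facts about a gadget.

First, its tight vertices induce a connected graph. The part of the body off the rim is connected and consists of tight vertices, and every rim vertex has a neighbor in it. The tight vertices of a connector form a clique containing $b_1$, which is adjacent to the tight rim vertex $r$.

Second, every vertex that is not tight has at least two tight neighbors in its own gadget. A port has its $\lambda$ neighbors in the body, and $b_\lambda$ has $b_1,\dots,b_{\lambda-1}$.

Now $H$ omits at most one edge at each of its vertices, and none at a tight vertex. So if $H$ meets a gadget, the second fact shows that it contains a tight vertex of the gadget. By the first fact it contains all the tight vertices. It then contains their neighbors, which include the rest of the gadget.

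Finally, suppose $H$ meets the gadget of $u$, and consider a connector for a clause of $u$. Its vertex $b_\lambda$ has only $\lambda-1$ edges that are not links. Hence $H$ contains a link at $b_\lambda$, and so it meets the gadget of a member of the clause. □

**Lemma 4.2** *If the system has a nonempty closed set $X$ of volume $V$, then $G$ has a $\lambda$-vertex-connected subgraph that lies within the gadgets of $X$. This subgraph has $O(V)$ edges.*

**Proof:** For each clause of each node in $X$, select one member that lies in $X$. Fix one node of $X$, and keep only the nodes that can be reached from it by following selections. Let $H$ consist of the gadgets of these nodes and the links to selected members. Then $H$ has more than $\lambda$ vertices and $O(V)$ edges.

Let $F$ be a set of at most $\lambda-1$ vertices. We show in three steps that $H-F$ is connected.

*The surviving vertices of each body lie in one component.* Together with the paths $r\,b_1b_2\,r'$, the body forms a subdivision of a $\lambda$-vertex-connected graph. Deleting a subdividing vertex amounts to deleting an edge of that graph. A $\lambda$-vertex-connected graph stays connected when at most $\lambda-1$ vertices and edges in total are deleted.

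*All the bodies lie in the same component.* Suppose $v$ is selected for a clause of $u$. Each of the $\lambda$ connectors for this clause gives a path from its vertex $r$, through $b_1$ and $b_\lambda$, to a port of $v$. These $\lambda$ paths are vertex-disjoint, so one of them avoids $F$. Every kept node is reachable by selections from the fixed node, and the assertion follows.

*Every surviving connector vertex reaches a body.* In $H$, each of the $\lambda$ vertices of a connector has one neighbor in a body, and these neighbors are distinct. Thus each connector vertex has $\lambda$ paths to bodies that share only their first vertex. If that vertex survives, one of the paths avoids $F$. □

## 4.3 Proofs of the hardness results

**Proof of Theorem 1.4:** Choose an integer $t>5/\epsilon$. Then

$$t+4<\epsilon t^2,\qquad t^2>(1-\epsilon)(t+1)^2. \tag{3}$$

Given an instance of Subset Sum, form the system of Lemma 3.1, make it normal by Lemma 3.2, and build $G$. This takes polynomial time. The number $n$ of vertices of $G$ satisfies

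$$L^{dt^2}\le n=O\bigl(L^{d(t+1)^2}\bigr).$$

For a yes-instance, Lemmas 3.1(i), 3.2(i) and 4.2 give a $\lambda$-vertex-connected subgraph with $O(L^{d(t+4)}\log L)$ edges. By (3), this is at most $n^\epsilon$ when $L$ is large enough.

For a no-instance, let $H$ be a nonempty subgraph of minimum degree at least $\lambda$. By Lemmas 4.1, 3.2(ii) and 3.1(ii), $H$ meets at least $L^{dt^2}$ gadgets. By (3), this is at least $n^{1-\epsilon}$ when $L$ is large enough. □

**Proof of Corollary 1.2:** Run the reduction above with $\epsilon/3$, and let $n_0$ be the number of vertices produced. Lengthen the cycle in the gadget of the root until that gadget has at least $n_0/\delta$ vertices, and let $k$ be its number of vertices. The new graph has $n=O(n_0/\delta)$ vertices, and $n-k\le n_0\le\delta n$. Give cost zero to the edges inside this gadget and cost one to all other edges.

Every nonempty closed set contains the root. So for a yes-instance, Lemma 4.1 shows that the subgraph of Lemma 4.2 contains all $k$ vertices of the enlarged gadget. Its number of unit-cost edges does not depend on the length of that cycle, so its cost is at most $n_0^{\epsilon/3}$.

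For a no-instance, every feasible subgraph meets at least $n_0^{1-\epsilon/3}$ gadgets and uses an edge inside each of them. Its cost is therefore at least $n_0^{1-\epsilon/3}-1$. The ratio of the two bounds exceeds $n^{1-\epsilon}$ when $L$ is large enough. □

# 5 The approximation algorithm

In this section we prove Theorem 1.5. The term "$\lambda$-connected" refers to edge or vertex connectivity, according to the version being solved.

## 5.1 The algorithm and its running time

Let $G_\theta$ be the spanning subgraph formed by the edges of cost at most $\theta$.

**Algorithm Threshold**

1. Try the edge costs $\theta$ in increasing order. For each, run Split on the whole vertex set of $G_\theta$. Stop as soon as some call returns a set $U$.
2. Output a $\lambda$-connected spanning subgraph of $G_\theta[U]$ with at most $\lambda|U|$ edges.

For both kinds of connectivity, every $\lambda$-connected simple graph has such a spanning subgraph, and it can be found in polynomial time [10].

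**Procedure Split$(U)$**

1. If $|U|<\max\{k,\lambda+1\}$, report failure.
2. If $G_\theta[U]$ is $\lambda$-connected, return $U$.
3. Otherwise, recurse on two proper subsets $U_1,U_2$ whose union is $U$.

   (a) In the edge version, they are the sides of a cut with fewer than $\lambda$ edges.

   (b) In the vertex version, $|U_1\cap U_2|<\lambda$ and no edge joins $U_1\setminus U_2$ to $U_2\setminus U_1$.

Give a set $U$ the weight $\max\{0,|U|-\lambda+1\}$. The weights of $U_1$ and $U_2$ sum to at most the weight of $U$. A set that passes the test in Step 1 of Split has positive weight, so at most $n$ sets do so at each depth of the recursion. The depth is at most $n$. Hence there are $O(n^2)$ calls for each $\theta$, and the algorithm runs in polynomial time.

## 5.2 The performance guarantee

In Step 3 of Split, every $\lambda$-connected subgraph of $G_\theta[U]$ lies within $U_1$ or within $U_2$. So Split succeeds whenever $G_\theta$ contains a feasible solution.

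In particular, it succeeds when $\theta$ is the largest edge cost in an optimal solution. The algorithm therefore stops with $\theta\le OPT$, and its output costs at most $\lambda n\theta\le\lambda n\cdot OPT$. This proves Theorem 1.5.

# 6 Closing remarks

## 6.1 Future research

Corollary 1.2 allows a constant fraction of the vertices to be omitted, while the spanning case of the edge version has a constant ratio. It would be interesting to determine the best ratio as a function of $n-k$.

Our reduction does not preserve planarity. How well can the $(k,3)$-subgraph problem and the 3-girth be approximated in planar graphs?

Finally, our bounds determine the exponent of $n$ but not the lower-order factors. We do not know whether the $\lambda$-girth can be approximated within $n/\log^c n$ for every constant $c$.
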